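\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Unramified extensions of quadratic number fields with Galois group $SL_n(q)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be a power of a prime $p\equiv 3\bmod 4$, $p>3$. For every sufficiently large $n$, we obtain $SL_n(q)$ and $PSL_n(q)$ as Galois groups of everywhere unramified extensions of infinitely many quadratic fields. For odd $n$, we also obtain them over $\qq$ with all inertia groups of order at most $2$. These appear to be the first such results for an infinite family of simple groups of Lie type.
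\end{abstract}
\keywords{Inverse Galois theory; unramified extensions; mod $p$ Galois representations.}
\maketitle

\section{Statement of main result}

A folklore conjecture predicts that each finite group is the Galois group of an extension of a quadratic field which is unramified at all places, finite and infinite. The heuristics of Wood \cite{Wood} make this quantitative. For groups generated by involutions, such as the nonabelian simple groups, K\"onig, Neftin and Sonn \cite[Question 2]{KNS} ask for more: a tame realization over $\qq$ with all inertia groups of order at most $2$. We prove the following.

\begin{theorem}\label{thm:main}
Let $q$ be a power of a prime $p\equiv 3\bmod 4$, $p>3$. There is an integer $n_0(q)$ such that the following hold for all $n\ge n_0(q)$.
\begin{itemize}
\item[i)] Infinitely many imaginary quadratic fields have an unramified Galois extension with group $SL_n(q)$.
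\item[ii)] If $n$ is odd, there are infinitely many linearly disjoint, tamely ramified $SL_n(q)$-extensions of $\qq$ whose inertia groups all have order at most $2$. In this case a positive proportion of imaginary quadratic fields satisfy i).
\end{itemize}
Passing to subextensions gives the same assertions for $PSL_n(q)$.
\end{theorem}

The conjecture is classical for alternating groups \cite{Uchida,Yamamoto}. K\"onig proved it for $SL_2(q)$ with $q=5,7,9$, and for infinitely many of the groups $2.A_n$ \cite{K7,K5,K}. Some further small simple groups, among them $PSL_2(11)$, $PSL_3(3)$, $PSp_6(2)$ and $M_{11}$, are treated in \cite{KRS,KNS}. We know of no earlier result covering infinitely many simple groups of Lie type. Without conditions on ramification, linear groups of large rank have been realized over $\qq$ in \cite{Voelklein,DR,Nesterov}.

As in \cite{KRS,KNS}, we specialize a family whose geometric inertia has order $2$. Ours comes from the mod $p$ cohomology of surfaces fibered over a curve $C$. Following the idea of \cite{Voelklein}, we use rank one coefficients $L$ to obtain a linear group. The difficulty lies in the bad primes of the family, above all $p$ itself. There, classes of Hodge types $(2,0)$ and $(0,2)$ contribute the cyclotomic character, whose order on inertia is $p-1$. We degenerate the surface $p$-adically until its cohomology is a direct sum of small pieces, and move each piece to a position where $L$ cancels this character. The degeneration is in the spirit of Viro's patchworking, and Lemma \ref{lem:patch} is a cohomological relative of Harbater's patching. We construct $C$ in Section \ref{sec:curve} and treat the local problems in Sections \ref{sec:ell} and \ref{sec:p}.

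\section{Technical tools}

Put $N=q-1$ and $m=(p-1)/2$, so that $m$ is odd and $m\ge 3$. Sheaves have coefficients in $\ff_q$, and cohomology is taken over an algebraic closure. We write $H^2_!$ for the image of $H^2_c\to H^2$. For a character $\alpha$ of a group of roots of unity, $\alpha(f)$ is the associated Kummer sheaf, or the Kummer character if $f$ is a constant. The quadratic character is denoted by $\chi$.

Call a Galois representation over $\qq_\ell$ \emph{mild} if it is unramified, or if $\ell$ is odd and it becomes unramified over $\qq_\ell(\sqrt\ell)$. Direct sums and tensor products of mild representations are mild. By Krasner's lemma, the fibers of a lisse sheaf over a local field are locally constant as Galois representations. So mildness is an open condition.

\begin{lemma}\label{lem:sieve}
Let $\Sigma$ be a finite set of primes and $U\subset\mathbb{A}^j_{\zz[1/\Sigma]}$ an open subscheme whose complement has codimension at least $2$ in the generic fiber. Assume $U(\ff_\ell)\neq\emptyset$ for all $\ell\notin\Sigma$. Then $U(\zz[1/\Sigma])$ has a point outside any given thin set, lying in given nonempty open subsets of $\qq_\ell^j$ for $\ell\in\Sigma$ and in a given nonempty open cone of $\rr^j$.
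\end{lemma}
\begin{proof}
The conditions at $\Sigma$ hold on a coset of a lattice in $\zz[1/\Sigma]^j$. By Ekedahl's sieve \cite{Ekedahl}, a positive proportion of its points in the cone reduce into $U$ at every $\ell\notin\Sigma$. Thin sets have density zero \cite[\S3.4]{Serre}.
\end{proof}

We have two ways of finding points over $\ff_\ell$. The first is that, in a family of finite type over $\zz$, the exceptional locus of Bertini's theorem lies in a hypersurface of bounded degree. General members therefore exist over $\ff_\ell$ once $\ell$ exceeds a bound depending only on the family. We call this \emph{Bertini for large $\ell$}. The second works for all $\ell$.

\begin{lemma}\label{lem:sqfree}
Let $X/\ff_\ell$ be a smooth projective geometrically connected curve of genus at most $g$, and $E$ an effective divisor. Let $\mathcal N_1,\mathcal N_2$ be line bundles whose degrees are large in terms of $g$ and $\deg E$ only. Then there are sections $a_i$ of $\mathcal N_i$, with prescribed restrictions to $E$, such that $a_1a_2$ has only simple zeros outside $E$.
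\end{lemma}
\begin{proof}
Fix $R$ large in terms of $g$. Prescribe in addition nonzero values at the boundedly many points outside $E$ with residue field of size at most $R$, and choose the $a_i$ at random. A further point of degree $e$ can be a double zero of $a_i\ne0$ only if $2e\le\deg\mathcal N_i$, and a common zero only if $e\le\min_i\deg\mathcal N_i$. By Riemann--Roch, vanishing on a divisor of degree $j\le\deg \mathcal N_i$ imposes at least $\min(j,\deg\mathcal N_i-O(1))\ge 3j/4$ conditions. So each of these three events has probability at most $\ell^{-3e/2}$. There are at most $(2g+2)\ell^e$ points of degree $e$, and the total probability is $O_g(R^{-1/2})$.
\end{proof}

The next lemma replaces the theory of vanishing cycles at $p$. Analytic spaces are Berkovich spaces.

\begin{lemma}\label{lem:patch}
To each smooth surface $U/\qq_p$ with a lisse sheaf $\mathcal G$ one can attach a relatively compact open set $U^\circ\subset U^{an}$ such that the following holds. Let $(U_i,\mathcal G_i)$ and $(U',\mathcal F)$ be such pairs. Suppose given open immersions $U_i^\circ\to U'^{an}$ with disjoint images, under which $\mathcal F$ becomes $\mathcal G_i\otimes\varepsilon_i$ for Galois characters $\varepsilon_i$. Then $\bigoplus_i H^2_!(U_i,\mathcal G_i)\otimes\varepsilon_i$ is a subquotient of the Galois module $H^2_c(U',\mathcal F)$.
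\end{lemma}
\begin{proof}
Algebraic and analytic cohomology with compact support agree for all torsion sheaves, and the latter commutes with increasing unions of open sets \cite[\S7.1, \S5.2]{Berkovich}. By finiteness, we can choose $U^\circ$ such that $H^2_c(U^\circ,\cdot)\to H^2_c(U,\cdot)$ is onto for both $\mathcal G$ and $\mathcal G^\vee$. A class in $H^2(U,\mathcal G)$ that vanishes on $U^\circ$ then has zero cup product with $H^2_c(U,\mathcal G^\vee)$, and is zero by Poincar\'e duality on $U$. So the image of $H^2_c(U^\circ,\mathcal G)\to H^2(U^\circ,\mathcal G)$ is isomorphic to $H^2_!(U,\mathcal G)$. Now the composite
\[
\bigoplus_i H^2_c(U_i^\circ,\mathcal F)\longrightarrow H^2_c(U',\mathcal F)\longrightarrow\bigoplus_i H^2(U_i^\circ,\mathcal F)
\]
is diagonal, by disjointness. Its image is the asserted direct sum.
\end{proof}

\subsection*{A family of surfaces}
Let $C$ be a smooth projective curve of genus $g$ with a rational point $P$ and a lisse sheaf $L$ of rank one. Fix an effective divisor $Z$ of degree $r$ and an extension
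\begin{equation}\label{eq:ext}
0\to\oo(-cP)\to W\to\oo(cP)\to0 .
\end{equation}
Lift $Z$ to the section of $\pp(W)$ given by \eqref{eq:ext}. Let $S$ be the blow-up along this lift, with exceptional divisor $E$, and put $\oo(D)=\oo_{\pp(W)}(3)\otimes\oo_C(bP)\otimes\oo(-E)$. Sections $f$ of $\oo(2D)$ are binary sextic forms with coefficients in $\oo(2bP)$ which vanish doubly along the lift of $Z$. We always take $b$ large in terms of $g,c,r$. Then, in every characteristic, $2D$ is very ample and $H^1(S,\oo(2D))=0$.

Over an infinite field, if $Z$ is reduced and $c\ge 2g+r$, then \emph{every} semistable rank two bundle $W$ of trivial determinant, with \emph{any} lift of $Z$ to $\pp(W)$, arises in this way. Indeed, $W(cP-Z)$ is globally generated and has no $H^1$. So a general section of $W(cP)$ with prescribed nonzero values on $Z$ vanishes nowhere.

Let $B$ be the curve $f=0$ and $X$ the double cover $w^2=f$ of $S$. In characteristic zero, with $Z$ reduced, put
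\[
V(f)=H^2_c(S\setminus B,\,L\otimes\chi(f))(1).
\]
This is the part of $H^2(X,L)(1)$ on which the covering involution acts by $-1$. Call $f$ \emph{smooth} if $B$ is. In that case ordinary and compactly supported cohomology of $L\otimes\chi(f)$ agree, and they vanish outside degree $2$ because $S\setminus B$ is affine. The Euler numbers of $S$ and $B$ are $4-4g+r$ and $2r-20b-12(g-1)$. Hence
\begin{equation}\label{eq:dim}
n:=\dim V(f)=20b+8(g-1)-r .
\end{equation}
The $V(f)$ with $f$ smooth form a lisse sheaf as $f$, $Z$ and the class of \eqref{eq:ext} vary. Below, reflections have order $2$.

\begin{lemma}\label{lem:PL}
\begin{itemize}
\item[i)] Let $\ell\nmid 2p$, and let $f$ be smooth over $\qq_\ell$. Suppose all the data extend to $\zz_\ell$, with $C$ smooth and $L$ lisse, and that $X$ mod $\ell$ has at worst ordinary double points. Then $V(f)$ is mild. If the geometric double points form at most one orbit under the covering involution, inertia acts trivially or through a reflection.
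\item[ii)] Over a local field of characteristic zero, suppose that the only singularity of $f_0=0$ is a rational node $x$, and that $L_x$ is trivial. For every Galois character $\varepsilon$ with $\varepsilon^2=1$, there is a smooth $f$ with $V(f)\cong V(f_0)\oplus\varepsilon$. Blowing up $x$ does not change $V(f_0)$.
\end{itemize}
\end{lemma}
\begin{proof}
We apply the Picard--Lefschetz formula \cite[Exp.~XV]{SGA} to the \'etale cover trivializing $L$, whose degree is prime to $p$. In even dimension, inertia acts on each vanishing cycle through a character of order at most $2$, and trivially on their orthogonal complement. This gives i).

For ii), take $f=f_0+tf'$ with $f'(x)\neq0$. The monodromy at $t=0$ is a reflection. Over the henselization at $t=0$, the sheaf is therefore $V^+\oplus(V^-\otimes\chi(t))$ with $V^\pm$ lisse. Here $V_0^+=V(f_0)$, and $V^-_0$ has order at most $2$, since the vanishing cycle is defined up to sign. Take $t$ small in a suitable square class. Finally, blowing up $x$ adds to $S\setminus B$ a twice punctured line on which $\chi(f_0)$ has no cohomology.
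\end{proof}

\begin{proposition}\label{prop:mono}
If $L$ has geometric monodromy group $\ff_q^\times$, then the geometric monodromy group $G$ of $f\mapsto V(f)$ is $SL_n^\pm(q)$, the group of matrices of determinant $\pm1$.
\end{proposition}
\begin{proof}
We work over $\mathbb C$. The discriminant hypersurface is irreducible. So $G$ is generated by one conjugacy class of reflections $x\mapsto x+\langle x,\delta^*\rangle\delta$, where $\delta$ and $\delta^*$ are the classes of a vanishing sphere with coefficients in $L$ and $L^{-1}$.

\emph{$G$ is absolutely irreducible.} For general $f_0,f_1$, with zero curves $B_0,B_1$, consider the smooth threefold $\mathcal X\colon w^2=f_0+tf_1$ over the affine $t$-line. The quotient of $V$ by the span of the $\delta$ is the anti-invariant part of $H_2(\mathcal X,L)\cong H^4_c(\mathcal X,L)$. Over $S\setminus B_1$, the fibers of $\mathcal X\to S$ are affine lines and contribute nothing to this part. Hence it equals $H^2_c(B_1\setminus B_0,L\otimes\chi(f_0))=0$. Thus the $\delta$ span $V$, and likewise the $\delta^*$ span its dual. A nonzero invariant subspace therefore contains some $\delta$, and then all of them.

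\emph{$G$ is primitive.} Otherwise it is monomial, being irreducible and generated by reflections. It then maps to $S_n$ with abelian kernel, and reflections go to transpositions. However, $|2D|$ contains a versal deformation of the singularity $\xi^3+t^4$. So $G$ contains $W(E_6)$ as a reflection subgroup. This group has no nontrivial abelian normal subgroup and is not a product of symmetric groups, a contradiction.

By \cite{Wagner,ZS}, a finite irreducible primitive reflection group of dimension at least $9$ in odd characteristic either preserves a nondegenerate symmetric form, or is conjugate to the subgroup of determinant $\pm1$ in some $GL_n(q_0)$ or $GU_n(q_0)$.

The sections with a single node form a dense open subset of a vector bundle over $S$. We can therefore move the node along a loop on which the monodromy of $L$ is a generator $\zeta$ of $\ff_q^\times$. The vanishing sphere returns to itself, and we obtain an element of $G$ sending $\delta$ to $\pm\zeta\delta$. In the orthogonal case this forces $\zeta^2=1$. In the unitary case it forces $\zeta^{q_0+1}=1$, while traces show $\ff_{q_0^2}\subset\ff_q$. Both are impossible. In the linear case it forces $q_0=q$.
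\end{proof}

\section{The base curve}\label{sec:curve}

By a \emph{frame} we mean a connected trivalent metric graph $\Gamma$ consisting of disjoint copies of $\rr/\zz$, the \emph{strands}, and of further edges joining the vertices in pairs, the \emph{rungs}. Each strand carries a positive even number of vertices. All vertex positions and edge lengths are rational. A frame also includes a rational point $P^\flat$ in the interior of a strand edge, and for each strand an injective character $\kappa\colon\mu_m\to\ff_p^\times$. We write $T\Gamma$ for $\Gamma$ with all lengths multiplied by $T$, and $v$ for the $p$-adic valuation.

\begin{theorem}\label{thm:curve}
There is a frame $\Gamma$, with first Betti number $g$, such that the following holds for every $\ell_1$ and every sufficiently large and divisible $T$. There is a curve $C/\qq$ of genus $g$, with a rational point $P$ and a rank one lisse sheaf $L$, such that $L_P$ is trivial, $L$ has geometric monodromy group $\ff_q^\times$, and:
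\begin{itemize}
\item[i)] Each prime $\ell\ne p$ is of one of the following types, and those with $\ell\le\ell_1$ are of type (a).
\begin{itemize}
\item[(a)] $C$ has a smooth model over $\zz_\ell$ on which $L$ is lisse.
\item[(b)] The same holds over a ramified quadratic extension of $\qq_\ell$, whose involution $\tau$ acts nontrivially on the special fiber.
\item[(c)] $C$ has a semistable model over $\zz_\ell$ with geometrically irreducible special fiber, whose nodes all have the same thickness. The smooth locus contains $P$, and $L$ is lisse on it. Either $L$ is lisse at every node, or it has nontrivial monodromy around every vanishing cycle.
\end{itemize}
\item[ii)] Over $\qq_p$, the curve has split semistable reduction with rational components and skeleton $T\Gamma$, and $P$ retracts to $P^\flat$. The part of $C^{an}$ over a strand and its open rungs is a Tate curve with closed discs around rational points removed. If $z$ is the coordinate of this Tate curve, then $v(z)$ parametrizes the strand, and $L$ is an unramified twist of $\kappa(z)$.
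\end{itemize}
\end{theorem}

\begin{proof}
As in the Godeaux--Serre construction, we obtain the \'etale cover by restriction to a complete intersection. The ambient variety will be a Weil restriction of an elliptic curve.

\emph{Step 1: An elliptic curve.} Let $\gamma$ be the genus of $X_1(N)$, and $\zeta$ a primitive $m$-th root of unity. The Tate curve $\Gm/(\zeta x^{N/m})^{\zz}$, with its point $x$ of order $N$, defines a cusp with local parameter $x$. Let $\Delta$ be its Galois orbit. It consists of $\qq_p$-points, as $\mu_m\subset\qq_p$. We will choose a reduced member of $|k\Delta|$, with $k$ large and independent of $T$ and $\ell_1$.

Let $\ell\mid N$. Consider reduced divisors over $\qq_\ell$ whose points are unramified and represent curves of good reduction on which the marked point keeps order $N$. This is an open condition, and canonical lifts of ordinary curves provide such divisors of some degree $k_1\deg\Delta\ge2\gamma$. We argue as in \cite{MB}. The Abel--Jacobi map is submersive, so their classes minus $k_1\Delta$ cover a coset of an open subgroup of the compact group $\operatorname{Jac}(X_1(N))(\qq_\ell)$. If $j$ is a multiple of the index, then $j$ such classes can be chosen with sum zero. Their linear systems have no base points, so the divisors can be chosen disjoint. Thus $|k\Delta|$ has a member of the above kind for all sufficiently divisible $k$.

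The same argument applies to the first $2\gamma$ power sums of $2\gamma+1$ distinct units of $\zz_p$. For sufficiently divisible $k$, it gives distinct $u_1,\dots,u_k\in\zz_p^\times$ whose first $2\gamma$ elementary symmetric functions vanish. Trivialize $\oo(k\Delta)$ near each point of $\Delta$ so that the canonical section is $x^k$. By Riemann--Roch, the expansions of a section can be prescribed modulo $x^{k-2\gamma}$. For small $t\in\qq_p$, there is therefore a section whose expansion at each point of $\Delta$ is
\[
\prod_j(x-tu_j)+x^{k-2\gamma}O(t^{2\gamma+1}).
\]
Substitute $x=ty$ and apply Hensel's lemma. All zeros of this section are simple and $\qq_p$-rational, with $v(x)=v(t)$. We take $v(t)=T/m$.

For $\ell\nmid Np$, Lemma \ref{lem:sqfree} gives a reduced member mod $\ell$ which avoids the cusps. Outside codimension $2$, a member fails to be of this kind only by having one double point or one cusp, and not both. Lemma \ref{lem:sieve} now gives an \'etale $\qq$-algebra $F$ of degree $d=k\deg\Delta$ and an elliptic curve $\tilde A/F$ with a point of order $N$. At $p$ they are as just described. At each $\ell\ne p$ one of the following holds, and the first holds for $\ell\le\ell_1$:
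\begin{itemize}
\item[(a$'$)] $F$ is unramified, $\tilde A$ has good reduction, and the point keeps its order.
\item[(b$'$)] The same, except that inertia acts on the embeddings of $F$ by a transposition.
\item[(c$'$)] As in (a$'$), except for multiplicative reduction at one place of degree one.
\end{itemize}

Let $A$ be the quotient of $\tilde A$ by the marked point and $Y=\operatorname{Res}_{F/\qq}A$. Geometrically, $Y=A_1\times\dots\times A_d$. Push out the cover $\operatorname{Res}_{F/\qq}\tilde A\to Y$ along the trace to $\zz/N\cong\ff_q^\times$. This defines a sheaf $L$, trivial at the origin $P$. Let $H$ be the norm of $\oo_A(9\cdot0)$, which is the cube of a very ample bundle. We will cut out $C$ by $d-1$ sections of $H^e$ vanishing at $P$. By the Lefschetz theorem, $L|_C$ then has full monodromy.

\emph{Step 2: Equations at $\ell\ne p$.} In case (a$'$), Bertini for large $\ell$ gives a smooth complete intersection through $P$ with $e=1$, for all odd $\ell>\ell_0(d)$. Pulling back by multiplication by $2^j$ gives one with $e=4^j$. For the remaining primes there are only finitely many possible reductions of $(Y,H)$. On each, smooth complete intersections through $P$ exist for all large $e$, by \cite[Theorem 1.2]{BK}. We fix one $e=4^j\ge 4$ that works in all these cases, independently of $F$. We may assume $\ell_1$ large in terms of $d$ and $e$.

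In case (b$'$), $Y$ has good reduction $A_1\times A_1\times Y'$ over a ramified quadratic extension, and $\tau$ interchanges the first two factors. The bundle $H$ descends to the cube of a very ample bundle on $\operatorname{Sym}^2A_1\times Y'$. Take there a smooth complete intersection through the image of $P$, transversal to the diagonal. Its preimage is smooth, and its equations lift to $\tau$-invariant sections. This gives type (b).

In case (c$'$), use the minimal Weierstrass model for the multiplicative factor. On its smooth locus $L$ is lisse, since $\tilde A\to A$ is \'etale on N\'eron models. A general complete intersection through $P$ is geometrically irreducible mod $\ell$, transversal to the singular locus and smooth elsewhere. At each of its nodes it is \'etale over the Weierstrass model. This gives type (c).

\emph{Step 3: Equations at $p$.} Here $A_i=\Gm/x_i^{m\zz}$ has a skeleton of length $T$, and $L=\bigotimes_i\kappa_i(z_i)$ with fixed characters $\kappa_i$ of order $m$. For $1\le a<d$ and $1\le i\le d$, fix sets $\Delta_{ai},\Delta'_{ai}\subset\qq/\zz$, each with $9e$ elements and sum zero. We require $0\in\Delta_{aa}$ and $0\in\Delta'_{ad}$. For each $i$, we also require the $\Delta_{ai}$ to be disjoint from each other and from all $\Delta'_{a'i}$.

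For divisible $T$, lift $T\Delta_{ai}$ and $T\Delta'_{ai}$ to subsets of $A_i(\qq_p)$ with sum zero, lifting $0$ to the origin. These are the divisors of sections $\theta_{ai},\theta'_{ai}$ of $\oo(9e\cdot0)$. Scale them so that $v(\theta'_{ai}/\theta_{ai})$ on the skeleton is $T$ times a fixed function with rational break values. For a large fixed integer $\nu$, consider the equations
\begin{equation}\label{eq:theta}
\prod_i\theta_{ai}=p^{\nu T}\prod_i\theta'_{ai}\qquad(1\le a<d),
\end{equation}
which hold at $P$. Take the product of the minimal regular models of the $A_i$. View the $a$-th equation as a section of the line bundle given by the closure of the divisor of its left side. The right sides then vanish mod $p$.

Call the $i$-th coordinate of a point of the special fiber \emph{marked} if it is the reduction of a zero of some $\theta_{ai}$. This $a$ is unique. A solution mod $p$ either has $d-1$ marked coordinates, one for each $a$, or has $d$ of them, with one $a$ repeated. So the special fiber is a union of copies of the special fibers of the $A_i$, meeting transversally at the solutions of the second kind. Each of these polygons contains $9e(d-1)$ such crossings. The thickness of a crossing is the valuation of the right side of the repeated equation, which is $T$ times a fixed positive rational number. The skeleton is therefore $T\Gamma$ for a fixed frame $\Gamma$.

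Near a polygon, Hensel's lemma solves \eqref{eq:theta} uniquely for the $d-1$ marked coordinates. Projection to the remaining factor $A_i$ thus identifies the part over the strand and its open rungs with a complement of closed discs. The marked coordinates stay in residue discs around points of valuation divisible by $m$, so they contribute an unramified character to $L$. This proves ii), also for all equations sufficiently close to \eqref{eq:theta}.

\emph{Step 4: Global equations.} Complete intersections singular at $P$ have codimension $2$. The other singular ones form an irreducible family, whose general member is integral with one node, by Bertini's theorem. Apply Lemma \ref{lem:sieve} to the equations of geometrically integral curves that are smooth at $P$ and have at most one node. We approximate the above local equations at $p$, at all $\ell\le\ell_1$, and at the primes of types (b$'$) and (c$'$). Every other prime is then of type (a) or (c).
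\end{proof}

\section{Local behavior away from $p$}\label{sec:ell}

In this section and the next, $Z$ lies in $P+|2sP|$. Thus $r=2s+1$, and we take $c=2g+2s+1$. A \emph{mild member} over $\qq_\ell$ consists of a reduced such $Z$, an extension \eqref{eq:ext}, and a smooth $f$ with $V(f)$ mild. As noted above, it suffices to give a semistable $W$ of trivial determinant and a lift of $Z$ in place of \eqref{eq:ext}.

\begin{proposition}\label{prop:ell}
Let $s$ be large in terms of $g$, let $b$ be large in terms of $g,s$, and let $\ell_1$ be large in terms of $g,s,b$. Then every $(C,P,L)$ as in Theorem \ref{thm:curve} has a mild member over $\qq_\ell$ for each $\ell\ne p$.
\end{proposition}
\begin{proof}
Let $\mathcal C$ be the given model and $\bar C$ its special fiber. For types (a) and (c), apply Lemma \ref{lem:sqfree} to the normalization of $\bar C$ and lift. This gives a divisor $Z$ which is \'etale over $\zz_\ell$ and lies in the smooth locus. For types (a) and (b) we take $W$ trivial, with coordinates $x,y$, and lift $Z$ to $x=0$.

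\emph{Type (a), $\ell$ odd.} Lemma \ref{lem:sqfree} gives sections $a_1,a_2$ of $\oo(2bP)$ on $\bar C$ such that $a_1a_2$ has simple zeros and $a_2$ vanishes on $Z$. The curve $xy(a_1x^4+a_2y^4)=0$ has only nodes, and these include the centers of the blow-up. Any smooth lift $f$ is mild by Lemma \ref{lem:PL}~i).

\emph{Type (a), $\ell=2$.} Choose $a_1,a_2$ in the same way in $\oo(bP)$. Then $h=a_1x^3+a_2y^3$ is a section of $\oo(D)$ mod $2$ with smooth irreducible zero curve $B_h$. We seek a section $f'$ of $\oo(2D)$ for which $w^2+hw=f'$ is smooth. After lifting, $f=h^2+4f'$ then gives an unramified $V(f)$. We use the method of \cite{Poonen}.

The surface is singular above a point $z$ exactly when $z\in B_h$ and $df'=\sqrt{f'}\,dh$ at $z$. Fix $e_0$ large in terms of $g,s$. Prescribe the $1$-jets of $f'$ at the points of $B_h$ of degree at most $e_0$ so that $df'|_{B_h}\neq0$ there, and otherwise choose $f'$ at random. A point with $e_0<\deg z\le b/2$ is bad with probability $4^{-\deg z}$. These probabilities sum to less than $1/2$, since $B_h\to\bar C$ has degree $3$.

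For larger degrees, only the $O(b)$ zeros of $df'|_{B_h}$ matter. Add $hh'$ to $f'$, with $h'$ a random section of $\oo(D)$ vanishing at the prescribed points. This preserves those zeros and changes $df'$ by $h'dh$ along $B_h$. If $\deg z>b/2$, then $h'(z)$ is equidistributed over at least $2^{b/6}$ values, of which at most one is bad. The remaining probability is therefore $O(b2^{-b/6})$, and $f'$ exists.

\emph{Type (b).} The map $\bar C\to\bar C/\tau$ is ramified at $P$. Let $P'$ be the image of $P$, and choose a reduced $Z'\in|sP'|$ avoiding the branch points. Its pullback plus $P$ lifts to a $\tau$-invariant $Z$. On $(\bar C/\tau)\times\pp^1$, consider sextics with coefficients in $\oo(bP')$. For large $b$, their jets along any bounded set of fibers can be prescribed. Bertini for large $\ell$ gives one with nodes at $Z'\times\{0\}$ and smooth elsewhere, which meets the branch fibers transversally except for a simple tangency at $(P',0)$.

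Its pullback has nodes at $Z\times\{0\}$ and no other singularities. Lift it to a $\tau$-invariant section $f$ of $\oo(2D)$. Then $S$ and $B$ have good reduction over the quadratic extension, so $V(f)$ is mild.

\emph{Type (c).} Let $k$ be the common thickness. We want $L\otimes\chi(f)$ to have nontrivial monodromy around each vanishing cycle of $C$.

Suppose first that $L$ is lisse at the nodes. Glue two copies of the normalization of $\bar C$ crosswise over every node. This \'etale double cover lifts to $\varpi\colon\hat{\mathcal C}\to\mathcal C$, with involution $\sigma$. Let $\Theta$ be $k$ times the first component. It is a Cartier divisor with $\Theta+\sigma\Theta=\dv(\ell^k)$.

We need a line bundle $M$ on $\hat{\mathcal C}$, of degree zero on both components, with $\det\varpi_*M$ trivial. Mod $\ell$, take the trivial bundle on both components and use opposite gluing constants at the two points over each node, chosen Galois equivariantly. Lift this bundle. The determinant of its direct image lies in the kernel of reduction on $\operatorname{Pic}\mathcal C$, which is $2$-divisible, so a twist makes it trivial. The bundle $W=\varpi_*M$ is semistable on $C$, since its pullback is $M\oplus\sigma M$.

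If instead $L$ has nontrivial monodromy at the nodes, take the split double cover, $\Theta=0$ and $M=\oo$.

In both cases, let $x,y$ be local generators of $M,\sigma M$, and $u_1,u_2$ local equations of $\Theta,\sigma\Theta$. Consider the $\sigma$-invariant forms
\[
f=\Phi(u_1x^2,u_2y^2),
\]
with $\Phi$ a cubic form with coefficients in $\oo(2bP)$. Such a $\Phi$ defines a curve in the $\pp^1$-bundle over $\mathcal C$ attached to $\varpi_*(M^2(-\Theta))$. This bundle has the distinguished bisection $R\cong\hat{\mathcal C}$ where one of the two variables vanishes. Lift $Z$ to $R$.

By Bertini for large $\ell$, we can choose the curve mod $\ell$ as follows. Over the nodes it is \'etale over $\bar C$ and misses $R$. Elsewhere it is smooth and transversal to $R$, except for simple tangencies along the lift of $Z$. Lift $\Phi$ to $\zz_\ell$, keeping the tangencies. The resulting $f$ is a smooth section of $\oo(2D)$.

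Over $\zz_\ell[\sqrt\ell]$, normalize $u_1u_2$ to be $\ell^k$, or $1$ in the split case. The local coordinates $\eta=u_1x/(\sqrt{u_1u_2}\,y)$ define a $\pp^1$-bundle over $\mathcal C$ extending $\pp(W)$, and $f$ equals $u_2\Phi(\eta^2,1)$ up to squares. Blow up the lift of $Z$. Away from the nodes of $\bar C$, the divisor $B$ is relatively smooth, and $L\otimes\chi(f)$ is lisse on its complement and tame along it. Over a node, the situation is locally the product of a smooth pair with the node, and the latter carries the nontrivial tame sheaf $L\otimes\chi(u_2)$. The nearby cycles therefore vanish there. So the complex of nearby cycles is a single sheaf with trivial inertia action, and $V(f)$ is mild.
\end{proof}

\section{Local behavior at $p$}\label{sec:p}

\begin{theorem}\label{thm:p}
Let $s$ be large in terms of $\Gamma$, and $b$ large in terms of $\Gamma,s$. For all sufficiently large and divisible $T$, every $(C,P,L)$ as in Theorem \ref{thm:curve}~ii) has a mild member over $\qq_p$.
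\end{theorem}

We first compute the pieces from which $V(f)$ will be assembled.

\begin{lemma}\label{lem:models}
Let $\kappa$ have order $m$, and let $\lambda\in\{\kappa,\kappa\chi\}$. Consider each of the following sheaves on the open part of $\mathbb A^2_{\qq_p}$ where its arguments are defined and nonzero, and put $J=H^2_!(1)$.
\begin{itemize}
\item[i)] For $\lambda(u_1u_2)^{\pm1}\chi(1+u_1+u_2)$, the dimension of $J$ is $1$. Up to a mild character, $J$ is $\kappa(p)^{\pm\rho}$ for some $\rho=\rho(\lambda)\in\zz/m$.
\item[ii)] For $\lambda(u_1/u_2)\chi(1+u_1+u_2)$, the module $J$ is mild of dimension $1$.
\item[iii)] For $\chi(1+u_1u_2)$, the module $J$ is mild of dimension $1$.
\item[iv)] There is a sign $\epsilon$, depending only on $\kappa$ and the parity of $j$, such that for
\[
\kappa(z)\,\chi\big(z^j(1-z)\,\xi\,(1-\omega z^\epsilon\xi^2)\big),\qquad\omega\in\zz_p^\times,
\]
the module $J$ is unramified of dimension $2$.
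\end{itemize}
\end{lemma}
\begin{proof}
In i) and ii), the surface is the complement of four general lines in $\pp^2$, and the monodromy along each line is nontrivial. So $H^*_c=H^*$ is concentrated in degree $2$, and its dimension is the Euler number $1$. The two characters in i) are dual to each other and take values in $\ff_p^\times=\mu_m\times\{\pm1\}$. On inertia, every $\mu_m$-valued character is a power of $\kappa(p)$. This proves i). Interchanging $u_1$ and $u_2$ shows that the character in ii) is self-dual. In iii), $J$ is spanned by the vanishing cycle of the quadric $w^2=1+u_1u_2$, and is again self-dual.

For iv), pass to the unramified quadratic extension of $\qq_p$, which contains $\mu_{4m}$, and enlarge the coefficients. Push forward along $(z,\xi)\mapsto(z,\omega z^\epsilon\xi^2)$. Up to unramified twists of the summands, the K\"unneth formula gives
\[
J=\bigoplus_{\psi^2=\chi}I(\psi)\otimes I(\kappa\chi^j\psi^{-\epsilon})(1),\qquad
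I(\alpha)=H^1_c\big(\pp^1\setminus\{0,1,\infty\},\alpha(t)\chi(1-t)\big).
\]
All local monodromies here are nontrivial. Each $I(\alpha)$ is the reduction of a rank one summand in the $p$-adic $H^1$ of the Fermat curve of degree $4m$. This curve has good reduction, so the summand is crystalline. Given an embedding of the base field into the coefficients, $\alpha$ corresponds to an exponent in $\frac1{4m}\zz/\zz$. By the Hodge decomposition of the Fermat curve, the Hodge--Tate weight at that embedding is $0$ or $1$, according to which of the arcs $(0,\frac12)$ and $(\frac12,1)$ contains the exponent.

The exponent $\gamma$ of $\kappa$ has odd order $m>1$, and is the same for both embeddings because $p\equiv1\bmod m$. Choose $\epsilon$ so that $\gamma+\frac j2-\frac\epsilon4$ lies in $(\frac12,1)$ mod $1$. Then $\gamma+\frac j2+\frac\epsilon4$ lies in $(0,\frac12)$. The exponent of $\psi$ is $\pm\frac14$, so in all cases the two factors have different weights. After the Tate twist, their product is crystalline with all weights zero, and hence unramified.
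\end{proof}

Functions on $\Gamma$ will be continuous and piecewise linear. The coefficient of $\dv \varphi$ at a point is minus the sum of the outgoing slopes of $\varphi$. Thus, for a rational function $f$ on $C$, the divisor $\dv v(f)$ is the retraction of $\dv f$. Two divisors on $\Gamma$ are \emph{equivalent} if they differ by the divisor of a function with integer slopes.

\begin{lemma}\label{lem:trop}
\begin{itemize}
\item[i)] Fix an open interval in every strand edge of $\Gamma$. Each divisor of large degree supported on rational points is equivalent to a sum of distinct rational points of these intervals, with at least one in each.
\item[ii)] Let $D_0$ be a divisor supported on $C(\qq_p)$, with retraction $D_0^\flat$. Let $\varphi$ be a function on $T\Gamma$ which is integral at the integer points and linear between them. If $\dv\varphi+D_0^\flat$ is effective and meets the interior of every strand edge, then $\varphi=v(f)$ for some $f\in H^0(C_{\qq_p},\oo(D_0))$.
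\end{itemize}
\end{lemma}
\begin{proof}
i) Divisor classes of a given degree form a real torus, the tropical Jacobian \cite{MZ}. The rungs contain no cycle, so the Abel--Jacobi map on the product of the intervals is submersive. The torus is compact and connected, so sufficiently long sums of the image cover it. With at least three points in each interval, the solutions form locally a rational affine space on which no two points coincide identically.

ii) On the regular semistable model, $\varphi$ defines an extension of $\oo(D_0)$ of multidegree $\dv\varphi+D_0^\flat$. Remove from the special fiber one component of positive degree in each strand edge. What remains is a forest of rational curves with nonnegative degrees. It has $H^1=0$ and a section vanishing at none of the nodes. On each removed component, any values at its two nodes can be interpolated. So the section extends to the special fiber, $H^1$ vanishes there, and the section lifts.
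\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:p}]
We take $W$ trivial, put $\xi=x/y$, and lift $Z$ to $\xi=0$. Our section will be a small perturbation of
\begin{equation}\label{eq:f}
f_0=f_1\cdot(\xi+\xi^5)+f_2\cdot(\xi^2+\xi^4)+f_3\,\xi^3,\qquad f_i\in H^0(C,\oo(2bP)).
\end{equation}
We first construct the functions $v_i=v(f_i)$. All points and lengths chosen on $\Gamma$ are rational.

\emph{Step 1: The functions $v_1$ and $v_3$.} By Lemma \ref{lem:trop}~i), choose a reduced divisor $Z^\flat\sim(2s+1)P^\flat$ in the interiors of the strand edges, containing $P^\flat$ and a further point of each such edge.

Take all rungs together with every second edge of each strand. Let $w$ be the distance to the nearest vertex on these edges, and $0$ elsewhere. Each vertex lies on exactly two of them, so $\dv w=2E_0$ for a divisor $E_0$ of degree zero. At each vertex, let $j$ be $1$ plus the slope of $w$ in the positive direction of the strand. Attach to the vertex the sign $\epsilon$ of Lemma \ref{lem:models}~iv).

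Fix a small $\delta_0>0$. Mark the arc of radius $\delta_0$ around each point of $Z^\flat$. For a vertex at position $h$, mark the arc of its strand between $h+\epsilon\delta_0$ and $h-2\epsilon\delta_0$. The marked arcs are disjoint and cover less than half of each edge. For large $b$, Lemma \ref{lem:trop}~i) gives a reduced divisor $E_3\sim bP^\flat+E_0$ on the strands which contains the endpoints of the marked arcs and none of their interior points. Hence there is a function $v_3$ with $\dv v_3=2E_3-2bP^\flat$ whose slopes are congruent to those of $w$ mod $2$.

Next we define a function $\varphi>1$, constant on the rungs and of slope $\pm1$ on the strands. Its local minima on the strands are the points of $E_3$, with one local maximum between any two consecutive ones. In the marked arc of a vertex, put the maximum at $h-\epsilon\delta_0$. In the marked arc of a point of $Z^\flat$, put it at a very small distance $\delta$ from that point. Place the remaining maxima so that $\varphi$ has the same value at all vertices. This is possible because the unmarked arcs cover more than half of each edge. By first solving with $\delta=0$ and then perturbing, we can make $\delta$ as small as we like compared to all distances between extrema.

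Put $v_1=v_3+\varphi$. Then $\dv v_1=2E_1-2bP^\flat$, where $E_1$ is the set of maxima. Call the $2b$ points of $E_1+E_3$ \emph{centers}, and call $[t-\delta,t+\delta]$ the \emph{plateau} of the center $t$. For $t\in E_i$, replace $v_i$ on this plateau by its chord. Now $\dv v_i+2bP^\flat$ is the sum of the endpoints of the plateaus of $E_i$. For $i=1$ it contains $Z^\flat$.

The new difference $\varphi=v_1-v_3$ is constant on plateaus and rungs, and has slope $-\epsilon$ along the strand at each vertex. Both $v_i$ have odd slope on each rung. Each vertex lies midway between two adjacent centers.

From now on, multiply all lengths and function values by $T$. We may assume that the positions of all vertices and plateau endpoints, and the values of $v_1,v_3$ there, are divisible by $2m$.

\emph{Step 2: The function $v_2$.} Let $j_t\in\zz$ be the slope of $(v_1+v_3)/2$ on the plateau of $t$, and put $\lambda_t=\kappa\chi^{j_t}$. As $m$ is odd, there is a unique integer $\beta_t$ with
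\begin{equation}\label{eq:cong}
2\beta_t\equiv\rho(\lambda_t)\bmod m,\qquad T\delta\le\beta_t<T\delta+m .
\end{equation}
On each strand put
\[
\beta(h)=\max_t\Big(\beta_t-\tfrac12\operatorname{dist}(h,\text{plateau of }t)\Big),
\]
the maximum being taken over the centers of that strand.

Let $t,t'$ be the centers adjacent to a vertex. Between their plateaus, the slope of $(v_1+v_3)/2$ drops by $\frac12$ twice and changes by an odd integer at the vertex. So $j_t\equiv j_{t'}\bmod2$, and $\beta_t=\beta_{t'}$. It follows that $\beta$ has outgoing slope $\frac12$ in both strand directions at the vertex. Extend $\beta$ to each rung by letting it decrease with slope $1$ from both ends until the two pieces meet.

Put $v_2=(v_1+v_3)/2-\beta$. It has integer slopes and is integral at integer points. The divisor $\dv v_2+2bP^\flat$ has coefficient zero at the vertices and plateau endpoints. It is positive at the other break points of $\beta$, and each edge contains one of these. Replacing $v_2$ by its linear interpolation between integer points preserves these properties.

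Lemma \ref{lem:trop}~ii), applied to $2sP$, gives $Z\in P+|2sP|$ retracting to $Z^\flat$. Its points are $\qq_p$-rational, as their retractions are distinct. Applied to $2bP-Z$ and to $2bP$, the lemma gives $f_1,f_2,f_3$ with $v(f_i)=v_i$ and with $f_1$ vanishing on $Z$. The zeros of $f_1$ and $f_3$ are likewise simple and rational. The curve $f_0=0$ has nodes at $\xi=0$ and $\xi=\infty$ over each zero of $f_1$. In particular, $f_0$ is a section of $\oo(2D)$.

\emph{Step 3: The pieces.} Over an interval of a strand, a function without zeros or poles is a monomial in $z$ times $1+\eta$, where $v(\eta)$ is at least the distance to the ends of the interval. Over a neighborhood of a vertex, the same holds with a monomial in $z$ and $z-z_0$, where $z_0$ is the center of the removed disc. Near $P$ we use a local trivialization of $\oo(bP)$, which changes $f_0$ by a square.

We now embed the sets $U^\circ$ of Lemma \ref{lem:patch} for the sheaves of Lemma \ref{lem:models}. Up to isomorphism there are finitely many of them, independently of $T$. In each case below, the neglected terms are smaller than the retained ones by a factor whose valuation grows linearly with $T$. For large $T$, the quotient of $f_0$ by the displayed expression is therefore close to $1$ on $U^\circ$, and so is a square. We begin with the region $v(\xi)>0$. There the terms in $\xi^4$ and $\xi^5$ will be negligible, because $\varphi/2$ is much larger than $\max\beta$.

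\begin{itemize}
\item[1)] On either side of a plateau, at distance $2\beta_t$ from it, $\beta$ has a zero. Near this point, at $v(\xi)=\varphi/2$, we have
\[
f_0\approx f_2\xi^2(1+u_1+u_2),
\]
where $u_1,u_2$ are the leading monomials of $f_1/(f_2\xi)$ and $f_3\xi/f_2$. They are coordinates on the torus, and $u_1u_2=(z/z_0)^{\pm1}$ with $v(z_0)\equiv\mp2\beta_t\bmod m$. So $L\otimes\chi(f_0)$ is the sheaf of Lemma \ref{lem:models}~i) for $\lambda_t$, twisted by $\kappa(z_0)$ and a mild character. The resulting piece is $\kappa(p)^{\pm(\rho(\lambda_t)-2\beta_t)}$ up to a mild character. It is mild by \eqref{eq:cong}.

\item[2)] Over each endpoint of a plateau lies a zero $z_0$ of $f_1$ or $f_3$. Take $v(\xi)=\varphi/2+\beta$ in the first case and $v(\xi)=\varphi/2-\beta$ in the second. The dominant terms are $f_1\xi+f_2\xi^2$, respectively $f_2\xi^2+f_3\xi^3$. Expanding the factor $z-z_0$ gives
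\[
f_0\approx f_2\xi^2(1+u_1+u_2),\qquad u_1/u_2=-z/z_0 .
\]
Since $m\mid v(z_0)$, we obtain a mild twist of the sheaf of Lemma \ref{lem:models}~ii).

\item[3)] At a vertex $\beta$ is negative, so at $v(\xi)=\varphi/2$ the dominant terms are $f_1\xi+f_3\xi^3$. Rescale $z$ by $z_0$ and $\xi$ by a power of $p$. Up to a constant and a square, these terms become
\[
z^j(1-z)\,\xi\,(1-\omega z^\epsilon\xi^2),
\]
with $j$ and $\epsilon$ as in Step 1. Since $m\mid v(z_0)$, we obtain a mild twist of the sheaf of Lemma \ref{lem:models}~iv).
\end{itemize}

The symmetry $x\leftrightarrow y$ of \eqref{eq:f} gives a second copy of each piece in the region $v(\xi)<0$. Each set stays within bounded distance of a point of $T\Gamma\times\rr$, and the distances between these points grow with $T$. So the sets are disjoint.

Finally, $4b-r$ of the nodes found in Step 2 remain on $S$. Let $f=f_0+t^2f'$, with $f'$ a general section of $\oo(2D)$ and $t\in\qq_p^\times$ very small. Then $f$ is smooth, and the preceding approximations persist. At a remaining node, $f_0$ is a product of two local coordinates and $f'\ne0$. Rescaling these coordinates embeds the set $U^\circ$ of Lemma \ref{lem:models}~iii) in an arbitrarily small neighborhood of the node. The twist is mild, since the zeros of $f_1$ have $m\mid v(z)$.

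By Lemma \ref{lem:patch}, $V(f)$ has a mild subquotient of dimension
\[
2\big(4b+4b+2(2g-2)\big)+(4b-r)=20b+8(g-1)-r .
\]
By \eqref{eq:dim}, this is all of $V(f)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\begin{proof}
Take $\Gamma$ and $g$ from Theorem \ref{thm:curve}, and fix ten consecutive, sufficiently large values of $s$. Every large $n$ can be written as
\[
n=20b+8(g-1)-r,
\]
with $b$ large and $s$ one of these values, where $r=2s+1$ for odd $n$ and $r=2s$ for even $n$. Choose $\ell_1$ large in terms of $g,s,b$, then $T$ as in Theorem \ref{thm:p}, and then $(C,P,L)$ from Theorem \ref{thm:curve}. Let $\Sigma$ consist of $p$, the primes up to $\ell_1$, and the primes not of type (a). By Proposition \ref{prop:ell} and Theorem \ref{thm:p}, there is a mild member at every $\ell\in\Sigma$.

The spaces $H^0(S,\oo(2D))$ form a vector bundle over the space of divisors $Z$ and extension classes. So mild members persist when these data are perturbed. By strong approximation, choose an extension \eqref{eq:ext} over $\zz[1/\Sigma]$ close to the local ones. By Lemmas \ref{lem:sieve} and \ref{lem:sqfree}, choose $Z=P+Z'$ close to the local divisors, such that modulo each $\ell\notin\Sigma$ it is reduced except for at most one double point. Let $S$ be the surface attached to $Z$ if $n$ is odd, and to $Z'$ if $n$ is even.

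We now specify an open set of smooth sections $f$ on $S$ at each $\ell\in\Sigma$. For odd $n$, take those with $V(f)$ mild.

For even $n$, start with a general mild section on the surface attached to $Z$. On $S$ it has a single node, which lies over $P$, so Lemma \ref{lem:PL}~ii) applies. At $\ell=2$ it gives $f$ with $V(f)$ unramified. At odd $\ell\in\Sigma$ it gives $f$ with $V(f)$ mild and $\det V(f)$ ramified. Applied to a general real section with a node over $P$, it also gives a nonempty open cone on which complex conjugation has determinant $-1$.

Modulo finitely many $\ell\notin\Sigma$, the surface $S$ has a singular point. It is an ordinary double point, coming from the double point of the divisor blown up. At these primes we require $B$ to be smooth mod $\ell$ and to avoid this point. At all other $\ell\notin\Sigma$ we require $B$ to have at worst one node mod $\ell$, which excludes a set of codimension $2$. Each of these conditions can be met, by Bertini for large $\ell$.

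Lemma \ref{lem:sieve} gives a smooth $f$ over $\qq$ satisfying all these conditions, for which the Galois image on $V=V(f)$ is the full arithmetic monodromy group. By Lemma \ref{lem:PL}~i), $V$ is mild at every prime, and outside $\Sigma$ each nontrivial inertia group is generated by a reflection.

The character $(\det V)^2$ is unramified at all primes, hence trivial. By Proposition \ref{prop:mono}, the Galois image is therefore exactly $SL_n^\pm(q)$. In particular, the arithmetic and geometric monodromy groups agree. By enlarging the thin set, we can thus make the splitting field of $V$ linearly disjoint from any given number field.

If $n$ is even, let $K$ be the quadratic field cut out by $\det V$. It is imaginary, and it is ramified at every prime where $V$ is. As $V$ is mild, its splitting field is an unramified extension of $K$ with group $SL_n(q)$. Linear disjointness gives infinitely many such $K$.

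If $n$ is odd, then $V\otimes\det V$ is mild at every prime and has image $SL_n(q)$. This gives the extensions of $\qq$ in ii). Fix one of them. By Abhyankar's lemma, it becomes unramified over every imaginary quadratic field whose discriminant is divisible by all of its ramified primes. These fields have positive density. The Galois group does not drop, since $SL_n(q)$ is perfect.
\end{proof}

\begin{remark}
The hypothesis $p\equiv3\bmod4$ enters through \eqref{eq:cong}. The pieces of type 1) can only be moved in steps of length $2$, so the character to be cancelled must have odd order up to a quadratic twist. Our argument leaves the other characteristics open. It also gives no real quadratic fields, and the bound $n_0(q)$ it produces is very large.
\end{remark}

\end{document}
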